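\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\D{{\mathcal D}}
\def\cA{{\mathcal A}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cZ{{\mathcal Z}}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\EE{{\mathbf E}}
\def\PP{{\mathbf P}}
\def\ba{{\mathbf a}}
\def\bb{{\mathbf b}}
\def\bc{{\mathbf c}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}
\def\one{{\mathbf 1}}
\def\va{\varepsilon}
\def\vi{\varphi}
\def\Og{\Omega}

\begin{document}

\title{Two logarithms are enough for universal discretization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
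Universal discretization asks for one finite set of points that reproduces the $L_p$ norm of every function that is $v$-sparse with respect to a dictionary of $N$ functions. We determine how many independent random points this takes when the dictionary is uniformly bounded and satisfies a lower Riesz inequality with a fixed constant. For every $0<p<\infty$, relative accuracy $\va$ is reached with high probability by
$C\va^{-2}v^{\max\{1,p/2\}}\log(2v)\log(eN/v)$
points. Subsystems of the Walsh system show that this order is optimal for all $2\le v\le N$ and all small $\va$. The case $p=2$ gives the restricted isometry property for bounded orthonormal systems with the optimal dependence on $v$, $N$ and $\va$.
\end{abstract}

{\it MSC classification:} Primary 41A65; Secondary 46B09, 60G15, 65J05, 94A20.

\section{Introduction}\label{I}

This paper takes up the problem of universal discretization by random points, studied by Dai and Temlyakov in \cite{DT}. We start with the notation and the statement of the problem.

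Let $(\Og,\mu)$ be a probability space. For $0<p<\infty$ we put $\|f\|_p=(\int_\Og|f|^p\,d\mu)^{1/p}$, and $\|f\|_\infty$ stands for $\sup_{x\in\Og}|f(x)|$. A dictionary is a system $\D_N=\{\vi_i\}_{i=1}^N$ of measurable complex functions defined everywhere on $\Og$. For $\ba\in\CC^N$ we write $|\ba|_q$ for its $\ell_q$ norm and set
$$
f_\ba:=\sum_{i=1}^N a_i\vi_i .
$$
A vector with at most $v$ nonzero coordinates is called $v$-sparse, and $\Sigma_v(\D_N)$ is the set of all $f_\ba$ with $v$-sparse $\ba$. Logarithms are natural unless a base is shown.

\medskip
{\bf The problem of universal discretization by random points.} Let $\xi^1,\dots,\xi^m$ be independent random points with distribution $\mu$, and let $\va\in(0,1)$. Find how large $m$ must be for the inequalities
\begin{equation}\label{UD}
(1-\va)\|f\|_p^p\le\frac1m\sum_{l=1}^m|f(\xi^l)|^p\le(1+\va)\|f\|_p^p,\qquad\forall f\in\Sigma_v(\D_N),
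\end{equation}
to hold with high probability.
\medskip

As in \cite{DT}, the dictionary is assumed to be uniformly bounded,
\begin{equation}\label{UB}
\|\vi_i\|_\infty\le1,\qquad i=1,\dots,N,
\end{equation}
and to satisfy a lower Riesz inequality with a constant $K\ge1$,
\begin{equation}\label{Riesz}
|\ba|_2^2\le K\|f_\ba\|_2^2 .
\end{equation}

We next review the known results. The main theorem of \cite{DT} is the following.

\medskip
{\bf Theorem A.} \cite[Theorem 1.1]{DT} {\it Let $1\le p\le2$. Assume \eqref{UB}, and assume \eqref{Riesz} for all $\ba\in\CC^N$. If
$$
m\ge C(p)Kv\log N\,(\log(2Kv))^2\bigl(\log(2Kv)+\log\log N\bigr),
$$
then \eqref{UD} with $\va=1/2$ has probability at least $1-2\exp\bigl(-\frac{c(p)m}{Kv\log^2(2Kv)}\bigr)$.}
\medskip

Kosov and Temlyakov \cite{KT} proved the existence of good points for $0<p\le2$, with a similar number of logarithms. The best bound that we know of in the setting of Theorem A is due to Dai, Kosov and Murasko.

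\medskip
{\bf Theorem B.} \cite[Theorem 1.2]{DKM} {\it Let $1\le p\le2$, $4\le v\le N$, $K\ge16$, $0<\va\le1/2$ and $\lambda\ge e$. Assume \eqref{UB}, and assume \eqref{Riesz} for all $4v$-sparse $\ba$. If
$$
m\ge\lambda^2\va^{-2}\log(1/\va)\,Kv\log N\,\log v\,\log(Kv)\,\log\log(Kv),
$$
then \eqref{UD} has probability at least $1-2\exp(-c(p)\lambda\sqrt{\log\lambda})$.}
\medskip

For $p=2$ and an orthonormal dictionary, \eqref{UD} is the restricted isometry property (RIP) of the sampling matrix. For fixed $K$ and $\va$, the order $v(\log v)^2\log N$ was reached by Haviv and Regev \cite{HR}, and for bounded Riesz systems by Brugiapaglia, Dirksen, Jung and Rauhut \cite{BDJR}. Burstein, Iosevich and Krause recently removed one more logarithm for matrices of Fourier--Hadamard type.

\medskip
{\bf Theorem C.} \cite[Theorem 1.6]{BIK} {\it Let $F$ be a complex $N\times N$ matrix with $F^*F=NI$ and entries of modulus at most one. Let $0<\va<1/4$ and $A>0$. If
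$$
C(A)\va^{-5}v\log(2v/\va)\log(2eN/v)\le m\le N/2,
$$
then a uniformly chosen set of $m$ rows of $m^{-1/2}F$ has the RIP of order $v$ with constant $\va$ with probability at least $1-CN^{-A}$.}
\medskip

The authors of \cite{BIK} remark that $\va^{-5}$ can be lowered to $\va^{-2}\log(2/\va)$, and they leave the sharp dependence on $\va$ open. For $p>2$, good points are known to exist for uniformly bounded Riesz systems with $m\le C\va^{-7}v^{p/2}(\log N)^2$; see \cite[Theorem 3.9]{DTs}. In the opposite direction, B{\l}asiok, Lopatto, Luh, Marcinek and Rao \cite{BLLMR} showed that the Walsh system needs $cv\log v\log(N/v)$ random points when $\min\{v,N/v\}\ge(\log N)^C$.

We now state our results. Throughout the paper,
$$
p^*:=\max\{1,p/2\}.
$$

\begin{Theorem}\label{IT1}
Let $0<p<\infty$ and $1\le v\le N$. Assume that $\D_N$ satisfies \eqref{UB}, and that \eqref{Riesz} holds for all $2v$-sparse $\ba$. Let $\xi^1,\dots,\xi^m$ be independent random points with distribution $\mu$. If $\va\in(0,1)$ and
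\begin{equation}\label{main}
m\ge C\va^{-2}(Kv)^{p^*}\log(2Kv)\log\frac{eN}{v},
\end{equation}
then \eqref{UD} holds with probability at least
$$
1-\exp\Bigl(-\frac{\va^2m}{32(Kv)^{p^*}}\Bigr).
$$
The constant $C$ depends only on $p$, and it is absolute for $1\le p\le2$.
\end{Theorem}

Our second theorem is a matching lower bound.

\begin{Theorem}\label{IT2}
There are absolute constants $\va_0,\theta>0$ with the following property. For any $0<p<\infty$, $2\le v\le N$ and $K\ge1$ there is a dictionary $\D_N$ on a finite probability space which satisfies \eqref{UB}, satisfies \eqref{Riesz} for all $\ba\in\CC^N$, and for which \eqref{UD} fails with probability at least $\theta$ whenever $0<\va\le\va_0$ and
$$
m\le c(p)\va^{-2}Kv^{p^*}\log(2v)\log\frac{eN}{v}.
$$
Here $c(p)>0$ depends only on $p$. For $K=1$ the dictionary consists of $N$ Walsh functions.
\end{Theorem}

The next three remarks compare these theorems with earlier work.

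\begin{Remark}
For fixed $p$ and $K$, and a fixed failure probability below $\theta$, the number of random points needed in the worst case has the exact order
$$
\va^{-2}v^{p^*}\log(2v)\log(eN/v),\qquad 2\le v\le N,\quad 0<\va\le\va_0 .
$$
Theorem \ref{IT1} removes two of the four logarithmic factors in Theorem A, as well as the logarithms in its probability estimate. From Theorem B it removes the factor $\log(1/\va)\log v\log\log(Kv)$. In both cases it also replaces $\log N$ by $\log(eN/v)$ and lifts the restriction on $p$. For $p=2$ it extends the bound of Theorem C, for independent sampling, to all dictionaries satisfying \eqref{UB} and \eqref{Riesz}, and it gives the sharp dependence on $\va$.
\end{Remark}

\begin{Remark}
For $p\le2$ the two bounds also agree in $K$, as long as $K$ is at most a fixed power of $v$. We do not know whether $\log(2Kv)$ in \eqref{main} can always be replaced by $\log(2v)$. For a single subspace ($v=N$) and $p\le2$ it can: this follows from a theorem of Dai and Kosov \cite[Theorem 1.2]{DK}, which is proved by a different method and holds simultaneously for all $p\in[p_0,2]$, $p_0>0$. We also stress that Theorem \ref{IT2} concerns random points, and says nothing about the best deterministic choice of points.
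\end{Remark}

\begin{Remark}
Our proof borrows the following ideas. Splitting $|f|^p$ along approximate level sets goes back to \cite{BLM} and is used in \cite{HR,DT}. Nested partitions whose complexity varies from cell to cell belong to Talagrand's method \cite{T95,T21}. A preliminary discretization is used in \cite{DT}. The idea of charging the corrections made at all amplitude levels to a single potential is due to Burstein, Iosevich and Krause \cite{BIK}, and Lemma \ref{Lcode} is a variant of their estimate.

To these we add three steps. First, for $p<2$ we restart the correction process every $\lceil1/(2-p)\rceil$ levels from a suitable sparse center. This bounds its total cost by $\|f\|_p^p$. Second, a level set is described only to within a constant factor in amplitude, and all finer scales are treated at once by a Gaussian comparison. Third, the preliminary discretization is applied to a Gaussian width at the unit scale. The last two steps keep $\va$ out of the logarithms.
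\end{Remark}

Theorem \ref{IT1} with $p=2$, applied to the dictionary $\{\vi_i/K_0\}$, gives the following.

\begin{Corollary}\label{IC1}
Let $\{\vi_i\}_{i=1}^N$ be orthonormal in $L_2(\mu)$ with $\|\vi_i\|_\infty\le K_0$, and let $\Phi=m^{-1/2}(\vi_i(\xi^l))_{l\le m,\,i\le N}$. If
$$
m\ge C\va^{-2}K_0^2v\log(2K_0^2v)\log(eN/v),
$$
then, with probability at least $1-\exp(-\va^2m/(32K_0^2v))$, every $v$-sparse $\ba$ satisfies $(1-\va)|\ba|_2^2\le|\Phi\ba|_2^2\le(1+\va)|\ba|_2^2$.
\end{Corollary}

Section \ref{X} contains a conditional theorem, which bounds a Gaussian width in terms of a family of partitions. Section \ref{Y} constructs these partitions, and Section \ref{Z} derives Theorem \ref{IT1}. Theorem \ref{IT2} is proved in Section \ref{lb}. Section \ref{ssr} records two consequences for sparse sampling recovery.

\section{A conditional theorem on Gaussian widths}\label{X}

In Sections \ref{X}--\ref{Z} the letter $C$ denotes constants that depend only on $p$ and stay bounded when $p$ varies in a compact subset of $(0,\infty)$. We put
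$$
s:=Kv,\qquad L:=\log\frac{eN}v\ge1,\qquad R:=s^{1/\min\{p,2\}},\qquad H:=R^p=s^{p^*},
$$
and $J:=\lfloor\log_2R\rfloor+1$. Then
\begin{equation}\label{J}
2^{J-1}\le R<2^J,\qquad 1\le J\le C\log(2s),\qquad\sum_{j=0}^{J-1}2^{jp}\le CH .
\end{equation}
Let $q':=2L$, and let $q\in(1,2]$ be the conjugate exponent. If $\ba$ is $2v$-sparse, then $|\ba|_q\le(2v)^{1/2-1/q'}|\ba|_2$. Since $(N/v)^{1/q'}\le\sqrt e$, we get
\begin{equation}\label{q}
N^{1/q'}|\ba|_q\le\sqrt{2ev}\,|\ba|_2\qquad\text{for all $2v$-sparse }\ba .
\end{equation}

For a probability measure $\nu$, let $G$ be the isonormal process on the real space $L_2(\nu)$, that is, the linear centered Gaussian process with $\EE\,G(u)^2=\int u^2d\nu$. The Gaussian width of a set $U\subset L_2(\nu)$ is
$$
w_\nu(U):=\sup\Bigl\{\EE\max_{u\in U'}G(u):\ U'\subset U\text{ finite and nonempty}\Bigr\}.
$$
We use three classical facts; see \cite{BLuM,LT}.

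\begin{Lemma}\label{LG}
Let $(X_\tau)_{\tau\in I}$ and $(Y_\tau)_{\tau\in I}$ be centered Gaussian processes on a finite set $I$, with $\EE X_\tau^2\le\sigma^2$ for all $\tau$.
\begin{enumerate}[\rm(i)]
\item $\EE\max X_\tau\le\sigma\sqrt{2\log|I|}$.
\item {\rm(Sudakov--Fernique)} If $\EE(X_\tau-X_{\tau'})^2\le\EE(Y_\tau-Y_{\tau'})^2$ for all $\tau,\tau'$, then $\EE\max X_\tau\le\EE\max Y_\tau$.
\item $\PP\bigl(\max X_\tau>\EE\max X_\tau+\sigma\sqrt{2t}\bigr)\le e^{-t}$ for all $t>0$.
\end{enumerate}
\end{Lemma}

In this section and the next we work in the following finite setting. The general case is reduced to it in Section \ref{Z}.

\medskip
{\bf The finite setting.} The space is $\Og_n=\{1,\dots,n\}$ with the uniform probability measure $\nu_n$, and all norms of functions refer to this space. The functions $\vi_1,\dots,\vi_N$ on $\Og_n$ satisfy \eqref{UB}. We are given a finite nonempty set $T$ of $v$-sparse vectors such that for all $\ba,\bb\in T$
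\begin{equation}\label{F}
\|f_\ba\|_\infty\le R,\qquad\|f_\ba\|_p^p\le2,\qquad|\ba-\bb|_2^2\le2K\|f_\ba-f_\bb\|_2^2 .
\end{equation}
Here and below we write $u_\ba:=|f_\ba|^p$.

\begin{Definition}\label{D1}
An admissible family consists of partitions $\cP_J=\{T\}$, $\cP_{J-1},\dots,\cP_0$ of $T$, each refining the preceding one, and numbers $\ell_j(Q)\ge0$ for $Q\in\cP_j$, $0\le j<J$, such that
\begin{equation}\label{diam}
\|f_\ba-f_\bb\|_\infty\le2^{j+2}\qquad\text{whenever }\ba,\bb\in Q\in\cP_j,\quad 0\le j\le J,
\end{equation}
and
\begin{equation}\label{Kraft}
\sum_{j=0}^{J-1}\sum_{Q\in\cP_j}e^{-\ell_j(Q)}\le1 .
\end{equation}
Let $Q_j(\ba)$ be the cell of $\cP_j$ that contains $\ba$. The cost of the family is
$$
\Gamma:=\max_{\ba\in T}\sum_{j=0}^{J-1}2^{jp}\ell_j(Q_j(\ba)).
$$
\end{Definition}

\begin{Theorem}\label{XT1}
In the finite setting, suppose that there is an admissible family of cost $\Gamma$. Then
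$$
w_{\nu_n}(\{u_\ba:\ba\in T\})\le C\Bigl(\sqrt\Gamma+\sqrt{HLJ}+\sqrt{\log|T|}\Bigr).
$$
\end{Theorem}

\begin{proof}
{\it Step 1. Level sets.} For $Q\in\cP_j$ let
$$
W_j(Q):=\{x\in\Og_n:\ |f_\bb(x)|\ge2^j\text{ for all }\bb\in Q\}.
$$
Note that $W_J(T)=\emptyset$. If $x\notin W_j(Q)$, then \eqref{diam} gives $|f_\ba(x)|\le5\cdot2^j$ for all $\ba\in Q$.

Let $j<J$, and let $Q'\in\cP_{j+1}$ be the cell containing $Q\in\cP_j$. Then $W_{j+1}(Q')\subset W_j(Q)$, and we set
$$
D_j(Q):=W_j(Q)\setminus W_{j+1}(Q'),\qquad\omega_j(Q):=2^{jp}\nu_n(D_j(Q)).
$$
By the above,
\begin{equation}\label{band}
2^j\le|f_\ba(x)|\le10\cdot2^j,\qquad x\in D_j(Q),\quad\ba\in Q .
\end{equation}
For a fixed $\ba$, the sets $D_j(Q_j(\ba))$, $0\le j<J$, are disjoint and their union is $W_0(Q_0(\ba))$. Hence
\begin{equation}\label{omega}
\sum_{j=0}^{J-1}\omega_j(Q_j(\ba))\le\|f_\ba\|_p^p\le2
\end{equation}
and
\begin{equation}\label{dec}
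u_\ba=h_\ba+\sum_{j=0}^{J-1}u_\ba\one_{D_j(Q_j(\ba))},\qquad0\le h_\ba\le5^p .
\end{equation}
By Lemma \ref{LG}(i),
\begin{equation}\label{low}
\EE\max_{\ba\in T}G(h_\ba)\le C\sqrt{\log|T|}.
\end{equation}

{\it Step 2. One cell.} Fix $j<J$ and $Q\in\cP_j$. Write $D=D_j(Q)$ and
$$
X_{j,Q}:=\max_{\ba\in Q}G(u_\ba\one_D).
$$
We claim that
\begin{equation}\label{cell}
\EE X_{j,Q}\le C\sqrt{HL\,\omega_j(Q)} .
\end{equation}
By \eqref{band} and the mean value theorem, we have $|u_\ba-u_{\ba'}|\le C2^{j(p-1)}|f_\ba-f_{\ba'}|$ on $D$ for all $\ba,\ba'\in Q$. Let $\gamma_x$, $x\in D$, be independent complex random variables whose real and imaginary parts are independent standard Gaussians. Fix $\bb\in Q$ and put
$$
\zeta_i:=n^{-1/2}\sum_{x\in D}\gamma_x\vi_i(x),\qquad Y_\ba:=\operatorname{Re}\sum_{i=1}^N(a_i-b_i)\zeta_i .
$$
Then $\EE(Y_\ba-Y_{\ba'})^2=\|(f_\ba-f_{\ba'})\one_D\|_2^2$. Lemma \ref{LG}(ii) and H\"older's inequality give
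$$
\EE X_{j,Q}\le C2^{j(p-1)}\EE\max_{\ba\in Q}Y_\ba\le C2^{j(p-1)}\max_{\ba\in Q}|\ba-\bb|_q\Bigl(\sum_{i=1}^N\EE|\zeta_i|^{q'}\Bigr)^{1/q'}.
$$
Each $\zeta_i$ is a centered Gaussian variable with $\EE|\zeta_i|^2\le2\nu_n(D)$. So the last factor is at most $CN^{1/q'}\sqrt{L\nu_n(D)}$. Using \eqref{q} and \eqref{F}, we obtain
$$
\EE X_{j,Q}\le C\sqrt{L\,\omega_j(Q)}\ \max_{\ba\in Q}\Bigl(s\,2^{j(p-2)}\|f_\ba-f_\bb\|_2^2\Bigr)^{1/2}.
$$
If $p\le2$, then $s=H$, and \eqref{diam} and \eqref{F} give
$$
\|f_\ba-f_\bb\|_2^2\le2^{(j+2)(2-p)}\|f_\ba-f_\bb\|_p^p\le C2^{j(2-p)} .
$$
If $p>2$, then $\|f_\ba-f_\bb\|_2\le\|f_\ba-f_\bb\|_p\le C$ and $s2^{j(p-2)}\le sR^{p-2}=H$. In both cases \eqref{cell} follows.

{\it Step 3. All cells.} By \eqref{band}, the variance of $G(u_\ba\one_{D_j(Q)})$, $\ba\in Q$, is at most $C2^{jp}\omega_j(Q)$. Let $t>0$. We apply Lemma \ref{LG}(iii) to each cell, with $\ell_j(Q)+t$ in place of $t$. By \eqref{Kraft} and \eqref{cell}, with probability at least $1-e^{-t}$,
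$$
X_{j,Q}\le C\sqrt{\omega_j(Q)}\,\Bigl(HL+2^{jp}\bigl(\ell_j(Q)+t\bigr)\Bigr)^{1/2}\qquad\text{for all }j<J,\ Q\in\cP_j .
$$
On this event, the Cauchy--Schwarz inequality together with \eqref{omega} and \eqref{J} yields
$$
\max_{\ba\in T}\sum_{j=0}^{J-1}X_{j,Q_j(\ba)}\le C(HLJ+\Gamma+Ht)^{1/2}.
$$
Integrating this tail bound, we see that the expectation of the left-hand side is at most $C(HLJ+\Gamma)^{1/2}$. The theorem now follows from \eqref{dec} and \eqref{low}.
\end{proof}

\section{Construction of the partitions}\label{Y}

To use Theorem \ref{XT1} we need an admissible family of small cost.

\begin{Theorem}\label{YT1}
In the finite setting there is an admissible family of cost
$$
\Gamma\le CHL\log(2s+n/L).
$$
\end{Theorem}

The proof uses the inequality of Ball, Carlen and Lieb \cite{BCL}: for $1<q\le2$ and $\bx,\by\in\CC^N$,
\begin{equation}\label{BCL}
\frac{|\bx+\by|_q^2+|\bx-\by|_q^2}2\ge|\bx|_q^2+(q-1)|\by|_q^2 .
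\end{equation}

We shall describe a function by a short list of its rounded values, as in the sample compression schemes of learning theory \cite{LW}. Let
$$
\cZ:=\{z\in\CC:\ 2\operatorname{Re}z\in\ZZ,\ 2\operatorname{Im}z\in\ZZ,\ |z|\le R+1\},\qquad\cA:=\Og_n\times\cZ .
$$
Then $|\cA|\le81R^2n$, and every complex number of modulus at most $R$ lies within $1/2$ of a point of $\cZ$. The following lemma is modelled on the weighted count of corrections in \cite{BIK}. We use metric projections in $\ell_q$ instead of entropic updates, and we allow an arbitrary starting point $\bc\in T$.

\begin{Lemma}\label{Lcode}
There are functions $g_{\bc,S}$ on $\Og_n$, indexed by $\bc\in T$ and $S\subset\cA$, with the following property. For all $\ba,\bc\in T$ there are sets $S_j(\ba,\bc)\subset\cA$, $0\le j<J$, such that
\begin{equation}\label{code1}
\|f_\ba-g_{\bc,S_j(\ba,\bc)}\|_\infty\le2^{j+1},\qquad0\le j<J,
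\end{equation}
and
\begin{equation}\label{code2}
\sum_{j=0}^{J-1}4^j|S_j(\ba,\bc)|\le30\,vL\,|\ba-\bc|_2^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Fix $\bc$. For $S\subset\cA$ consider the closed convex set
$$
V(S):=\{\bb\in\CC^N:\ |f_\bb(x)-z|\le1/2\text{ for all }(x,z)\in S\}.
$$
If $V(S)\ne\emptyset$, let $\pi(S)$ be the unique point of $V(S)$ nearest to $\bc$ in the $\ell_q$ norm, and let $g_{\bc,S}:=f_{\pi(S)}$. Otherwise let $g_{\bc,S}:=0$.

Given $\ba\in T$, we start with $S=\emptyset$ and pass through the stages $j=J-1,\dots,0$. At stage $j$ we repeat the following step as long as possible: choose $x\in\Og_n$ with $|f_\ba(x)-g_{\bc,S}(x)|>2^{j+1}$, choose $z\in\cZ$ with $|f_\ba(x)-z|\le1/2$, and add $(x,z)$ to $S$. At all times $\ba\in V(S)$, and therefore
\begin{equation}\label{pot}
|\pi(S)-\bc|_q^2\le|\ba-\bc|_q^2 .
\end{equation}

Consider one step of stage $j$. Let $\bb$ and $\bb'$ be the values of $\pi(S)$ before and after it. Since $|f_{\bb'}(x)-f_\ba(x)|\le1$, we have
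$$
2^j\le2^{j+1}-1\le|f_{\bb'}(x)-f_\bb(x)|\le N^{1/q'}|\bb'-\bb|_q .
$$
Both $\bb$ and $\bb'$ belong to the old set $V(S)$. So does their midpoint, and hence $|\frac12(\bb+\bb')-\bc|_q\ge|\bb-\bc|_q$. We apply \eqref{BCL} with $\bx=\frac12(\bb+\bb')-\bc$ and $\by=\frac12(\bb'-\bb)$. As $q-1=1/(q'-1)\ge1/(2L)$, this gives
$$
|\bb'-\bc|_q^2-|\bb-\bc|_q^2\ge\frac{q-1}2|\bb'-\bb|_q^2\ge\frac{4^j}{4LN^{2/q'}} .
$$
In view of \eqref{pot}, stage $j$ ends after a finite number $n_j$ of steps. Summing over all steps and using \eqref{q}, we get
$$
\sum_{j=0}^{J-1}4^jn_j\le4LN^{2/q'}|\ba-\bc|_q^2\le8e\,vL\,|\ba-\bc|_2^2 .
$$
Let $S_j(\ba,\bc)$ be the set $S$ at the end of stage $j$. Then \eqref{code1} is the stopping condition. Also $|S_j(\ba,\bc)|\le\sum_{k\ge j}n_k$, so the sum in \eqref{code2} is at most $\frac43\sum_k4^kn_k$. Since $32e/3<30$, the lemma is proved.
\end{proof}

For $p<2$ a single application of the lemma is too expensive, because $\|f_\ba\|_2$ may be much larger than $\|f_\ba\|_p$. However, once $f_\ba$ is known to within $2^r$, its distance to a well chosen element of $T$ is controlled by the truncation of $|f_\ba|$ at height $2^r$. This is the reason for the restarts in the next proof.

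\begin{proof}[Proof of Theorem \ref{YT1}]
Let $B:=\lceil1/(2-p)\rceil$ if $p<2$, and $B:=J$ if $p\ge2$. Let $\cR$ be the set of positive integers among $J,J-B,J-2B,\dots$. For $0\le j<J$ let $r(j)$ be the least element of $\cR$ that is greater than $j$. Thus $r(j)-B\le j<r(j)$. For $r\in\cR$ and $\ba\in T$ put
$$
\delta_r(\ba):=\bigl\|\min\{|f_\ba|,2^r\}\bigr\|_2 .
$$

{\it Step 1. The partitions.} We use downward induction. The partition $\cP_J=\{T\}$ satisfies \eqref{diam} because $2R\le2^{J+2}$. As soon as $\cP_r$ has been defined for some $r\in\cR$, we choose in each of its cells a point at which $\delta_r$ is minimal over that cell. Let $\bc_r(\ba)$ denote the point chosen in $Q_r(\ba)$.

Suppose that $\cP_J,\dots,\cP_{j+1}$ have been defined. Put
$$
S_j(\ba):=S_j\bigl(\ba,\bc_{r(j)}(\ba)\bigr),
$$
and obtain $\cP_j$ by splitting each cell of $\cP_{j+1}$ according to the value of $S_j(\ba)$. If $\ba$ and $\bb$ lie in one cell of $\cP_j$, then $\bc_{r(j)}(\ba)=\bc_{r(j)}(\bb)$ and $S_j(\ba)=S_j(\bb)$. By \eqref{code1}, $f_\ba$ and $f_\bb$ are then within $2^{j+1}$ of the same function. This proves \eqref{diam}.

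{\it Step 2. The sizes of the sets $S_j(\ba)$.} We show that
\begin{equation}\label{budget}
\sum_{j=0}^{J-1}2^{jp}|S_j(\ba)|\le CHL,\qquad\ba\in T .
\end{equation}
Let $r\in\cR$ and $\bc=\bc_r(\ba)$. At every point of $\Og_n$,
$$
|f_\ba-f_\bc|\le4\min\{|f_\ba|,2^r\}+4\min\{|f_\bc|,2^r\}.
$$
Indeed, this follows from \eqref{diam} if one of $|f_\ba|$, $|f_\bc|$ is at least $2^r$, and from the triangle inequality otherwise. Since $\delta_r(\bc)\le\delta_r(\ba)$, we get $\|f_\ba-f_\bc\|_2\le8\delta_r(\ba)$. By \eqref{F}, $|\ba-\bc|_2^2\le128K\delta_r(\ba)^2$. Now \eqref{code2} gives
\begin{equation}\label{block}
\sum_{j:\,r(j)=r}4^j|S_j(\ba)|\le CsL\,\delta_r(\ba)^2 .
\end{equation}

If $p\ge2$, then $\cR=\{J\}$, $\delta_J(\ba)\le\|f_\ba\|_p\le\sqrt2$, and $2^{jp}\le R^{p-2}4^j$ for $j<J$. Since $sR^{p-2}=H$, \eqref{budget} follows from \eqref{block}.

Let $p<2$. Then $1\le B(2-p)\le3$. The upper bound implies $2^{jp}\le8\cdot2^{r(j)(p-2)}4^j$, so by \eqref{block}
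\begin{equation}\label{sumr}
\sum_{j=0}^{J-1}2^{jp}|S_j(\ba)|\le CsL\sum_{r\in\cR}2^{r(p-2)}\delta_r(\ba)^2 .
\end{equation}
The lower bound implies that the numbers $2^{r(p-2)}$ decrease by a factor of at least $2$ from one element of $\cR$ to the next larger one. Hence for every $y>0$
$$
\sum_{r\in\cR}2^{r(p-2)}\min\{y,2^r\}^2
=\sum_{\substack{r\in\cR\\2^r\le y}}2^{rp}+y^2\sum_{\substack{r\in\cR\\2^r>y}}2^{r(p-2)}
\le\Bigl(\frac1{1-2^{-p}}+2\Bigr)y^p .
$$
We take $y=|f_\ba(x)|$ and integrate over $x$. This bounds the sum on the right of \eqref{sumr} by $C\|f_\ba\|_p^p\le C$. Since $s=H$, \eqref{budget} follows.

{\it Step 3. The numbers $\ell_j$.} Let $\lambda:=\log(e+|\cA|/L)$. Then $1\le\lambda\le C\log(2s+n/L)$ and
$$
\sum_{S\subset\cA}e^{-\lambda|S|}=(1+e^{-\lambda})^{|\cA|}\le e^L .
$$
By construction, the cells of $\cP_j$ are exactly the nonempty fibers of the map $\ba\mapsto(S_j(\ba),\dots,S_{J-1}(\ba))$. We may therefore define
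$$
\ell_j(Q_j(\ba)):=\sum_{k=j}^{J-1}\bigl(\lambda|S_k(\ba)|+2L\bigr),
$$
and we have $\sum_{Q\in\cP_j}e^{-\ell_j(Q)}\le(e^{-2L}e^L)^{J-j}\le e^{-(J-j)}$. This gives \eqref{Kraft}. Changing the order of summation and using \eqref{budget} and \eqref{J}, we conclude that
$$
\sum_{j=0}^{J-1}2^{jp}\ell_j(Q_j(\ba))\le\frac1{1-2^{-p}}\sum_{k=0}^{J-1}2^{kp}\bigl(\lambda|S_k(\ba)|+2L\bigr)\le C\lambda HL
$$
for every $\ba\in T$, as required.
\end{proof}

\section{Proof of Theorem \ref{IT1}}\label{Z}

We need two standard deviation inequalities. The first combines the bounds of Chernoff and Hoeffding (see \cite{BLuM}). The second is a consequence of Bousquet's form \cite{Bou} of Talagrand's concentration inequality.

\begin{Lemma}\label{LCh}
Let $\bar Y$ be the average of $n$ independent copies of a random variable $Y$ with $0\le Y\le\Delta$. Then
$$
\PP\bigl(\bar Y<\tfrac12\EE Y\bigr)\le e^{-n\EE Y/(8\Delta)},\qquad\PP\bigl(\bar Y>\EE Y+1\bigr)\le e^{-2n/\Delta^2}.
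$$
\end{Lemma}

\begin{Lemma}\label{LB}
Let $U$ be a countable class of measurable functions with $0\le u\le\Delta$ and $\int u^2d\mu\le\sigma^2$. Let $\xi^1,\dots,\xi^m$ be independent with distribution $\mu$, and let $Z_m=\sup_{u\in U}|\sum_{l=1}^m(u(\xi^l)-\int u\,d\mu)|$. Then
$$
\PP\Bigl(Z_m>2\EE Z_m+\sigma\sqrt{2mt}+\tfrac43\Delta t\Bigr)\le e^{-t},\qquad t>0 .
$$
\end{Lemma}

For a probability measure $\nu$ on $\Og$ put
$$
T_\nu:=\{\ba\in\CC^N:\ \ba\text{ is $v$-sparse},\ \|f_\ba\|_{L_p(\nu)}\le1\},\qquad U_\nu:=\{u_\ba:\ \ba\in T_\nu\}.
$$
If \eqref{UB} holds and \eqref{Riesz} holds in $L_2(\nu)$ for $v$-sparse vectors, then
\begin{equation}\label{Nik}
\|f_\ba\|_\infty\le|\ba|_1\le R,\qquad\ba\in T_\nu .
\end{equation}
Indeed, $|\ba|_1^2\le v|\ba|_2^2\le s\|f_\ba\|_{L_2(\nu)}^2$. The right-hand side is at most $s$ if $p\ge2$, and at most $s\|f_\ba\|_\infty^{2-p}\le s|\ba|_1^{2-p}$ if $p<2$.

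The next theorem removes the dependence on $n$ from the results of Sections \ref{X} and \ref{Y}.

\begin{Theorem}\label{ZT1}
Let $\nu$ be a probability measure on $\Og$. Assume \eqref{UB}, and assume that $|\ba|_2^2\le K\|f_\ba\|_{L_2(\nu)}^2$ for all $2v$-sparse $\ba$. Then
$$
w_\nu(U_\nu)\le C\sqrt{HL\log(2s)} .
$$
\end{Theorem}

\begin{proof}
{\it Step 1. Passing to a net at the unit scale.} For $k=0,1,\dots$ let $T_k$ be a maximal subset of $T_\nu$ such that $\|u_\ba-u_\bb\|_{L_2(\nu)}>2^{-k}$ for distinct $\ba,\bb\in T_k$. Let $U_k:=\{u_\ba:\ba\in T_k\}$. By \eqref{Nik},
$$
\|u_\ba-u_\bb\|_\infty\le\max\{1,p\}\,H\bigl(|\ba-\bb|_1/R\bigr)^{\min\{1,p\}},\qquad\ba,\bb\in T_\nu .
$$
Hence the points of $T_k$ are $\eta_kR$-separated in the $\ell_1$ norm, where
$$
\eta_k:=\bigl(2^kH\max\{1,p\}\bigr)^{-1/\min\{1,p\}} .
$$
They lie in a union of $\binom Nv\le e^{vL}$ balls of radius $R$ and real dimension $2v$. Comparing volumes, we get $|T_k|\le e^{vL}(1+2/\eta_k)^{2v}$, and so
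\begin{equation}\label{Tk}
\log|T_k|\le Cv\bigl(L+\log(2s)+k\bigr).
\end{equation}
By maximality, $U_k$ is a $2^{-k}$-net of $U_\nu$ in $L_2(\nu)$. Lemma \ref{LG}(i) then gives
$$
w_\nu(U')\le w_\nu(U_k)+2^{-k}\sqrt{2\log|U'|}
$$
for every finite $U'\subset U_\nu$. We use this with $U'=U_{k+1}$ for each $k$, and then with an arbitrary $U'$ and $k\to\infty$. The result is
\begin{equation}\label{chain}
w_\nu(U_\nu)\le w_\nu(U_0)+\sum_{k\ge0}2^{-k}\sqrt{2\log|T_{k+1}|}\le w_\nu(U_0)+C\sqrt{vL\log(2s)} .
\end{equation}

{\it Step 2. Passing to a small space.} Let $n:=\lceil16H^2\log(4|T_0|^2)\rceil$. By \eqref{Tk}, $n\le(2s)^CL$. Choose $x_1,\dots,x_n$ independently according to $\nu$, and let $\nu_n$ be their empirical measure. Consider, for $\ba,\bb\in T_0$, the inequalities
\begin{align}
\|u_\ba-u_\bb\|_{L_2(\nu_n)}^2&\ge\tfrac12\|u_\ba-u_\bb\|_{L_2(\nu)}^2,\label{s1}\\
\|f_\ba-f_\bb\|_{L_2(\nu_n)}^2&\ge\tfrac12\|f_\ba-f_\bb\|_{L_2(\nu)}^2,\label{s2}\\
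\|f_\ba\|_{L_p(\nu_n)}^p&\le2 .\label{s3}
\end{align}
For $\ba\ne\bb$, the function $(u_\ba-u_\bb)^2$ is bounded by $H^2$ and has mean greater than $1$. Next,
$$
\|f_\ba-f_\bb\|_\infty^2\le2v|\ba-\bb|_2^2\le2s\|f_\ba-f_\bb\|_{L_2(\nu)}^2 .
$$
Finally, $u_\ba$ is bounded by $H$ and has mean at most $1$. By Lemma \ref{LCh}, each of these at most $3|T_0|^2$ inequalities fails with probability at most $e^{-n/(16H^2)}\le1/(4|T_0|^2)$. So we can fix $x_1,\dots,x_n$ for which all of them hold.

We regard a function $f$ on $\Og$ as the function $l\mapsto f(x_l)$ on $\Og_n$. By \eqref{Nik}, \eqref{s2} and \eqref{s3}, the set $T=T_0$ satisfies \eqref{F}. By \eqref{s1} and Lemma \ref{LG}(ii), $w_\nu(U_0)\le\sqrt2\,w_{\nu_n}(U_0)$. Theorems \ref{XT1} and \ref{YT1} therefore give
$$
w_\nu(U_0)\le C\Bigl(\sqrt{HL\log(2s+n/L)}+\sqrt{HLJ}+\sqrt{\log|T_0|}\Bigr)\le C\sqrt{HL\log(2s)} .
$$
Together with \eqref{chain}, this proves the theorem.
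\end{proof}

\begin{proof}[Proof of Theorem \ref{IT1}]
Let $\mu_m$ be the empirical measure of $\xi^1,\dots,\xi^m$, and let
$$
Z:=\sup_{u\in U_\mu}\Bigl|\int u\,d\mu_m-\int u\,d\mu\Bigr| .
$$
The supremum may be taken over a countable dense set of coefficient vectors, and $Z\le H$ by \eqref{Nik}. By homogeneity, $Z\le\va$ implies \eqref{UD}.

Since $0\in U_\mu$, symmetrization and the comparison of Rademacher and Gaussian averages (see \cite{LT}) give
$$
\EE Z\le Cm^{-1/2}\,\EE\,w_{\mu_m}(U_\mu).
$$
Fix the sample and let $\nu:=\frac12(\mu+\mu_m)$. Since $\nu\ge\mu/2$, Theorem \ref{ZT1} applies to $\nu$ with $2K$ in place of $K$. This changes its bound by at most a factor $C$. Every $u\in U_\mu$ has $\int u\,d\nu\le1+Z$, so $U_\mu\subset(1+Z)U_\nu$. Since $\mu_m\le2\nu$, Lemma \ref{LG}(ii) yields
$$
w_{\mu_m}(U_\mu)\le\sqrt2\,w_\nu(U_\mu)\le\sqrt2\,(1+Z)\,w_\nu(U_\nu)\le C(1+Z)\sqrt{HL\log(2s)} .
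$$
If the constant in \eqref{main} is large enough, it follows that $\EE Z\le\frac\va5(1+\EE Z)$, and hence $\EE Z\le\va/4$.

Every $u\in U_\mu$ satisfies $0\le u\le H$ and $\int u^2d\mu\le H$. We apply Lemma \ref{LB} with $\Delta=\sigma^2=H$ and $t=\va^2m/(32H)$. With probability at least $1-e^{-t}$ we obtain
$$
Z\le\frac\va2+\frac\va4+\frac{\va^2}{24}<\va ,
$$
which is the assertion of the theorem.
\end{proof}

\section{A lower bound for random points}\label{lb}

This section is devoted to Theorem \ref{IT2}. As in \cite{BLLMR}, the obstruction comes from the large number of subspaces of a binary vector space. To capture the dependence on $\va$ and the full range of $v$ and $N$, we use Talagrand's version of the Sudakov minoration for Rademacher sums.

\begin{Lemma}\label{LS}{\rm\cite[Section 6.4]{T21}}
Let $\bx^1,\dots,\bx^M\in[-1,1]^m$ satisfy $|\bx^\tau-\bx^{\tau'}|_2\ge\eta$ for $\tau\ne\tau'$. Let $\epsilon_1,\dots,\epsilon_m$ be independent uniform random signs. Then, with an absolute constant $c>0$,
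$$
\EE\max_{\tau\le M}\sum_{l=1}^m\epsilon_lx^\tau_l\ge c\min\bigl\{\eta\sqrt{\log M},\,\eta^2\bigr\}.
$$
\end{Lemma}

The Walsh functions on $\FF_2^k$ are the characters $\chi_r(y)=(-1)^{r\cdot y}$, $r\in\FF_2^k$.

\begin{Lemma}\label{Lpsi}
Let $0<p<\infty$ and $v\ge2$. There are an integer $k\ge1$ with $2^k\ge c(p)v^{p^*}$ and a convex combination $\psi$ of at most $v$ characters of $\FF_2^k$ such that
$$
\psi(0)=1,\qquad\sum_{y\ne0}|\psi(y)|^p\le\frac18 .
$$
\end{Lemma}

\begin{proof}
For $p\le2$ take $k=\lfloor\log_2v\rfloor$ and $\psi=2^{-k}\sum_r\chi_r=\one_{\{0\}}$. The same choice works if $p>2$ and $(v/p)^{p/2}<16$, because $v$ is then bounded in terms of $p$.

In the remaining case let $k\ge1$ be the largest integer with $2^k\le\frac18(v/p)^{p/2}$. Let $\psi=v^{-1}\sum_{i=1}^v\chi_{r_i}$, where the $r_i$ are independent and uniform on $\FF_2^k$. For $y\ne0$ the values $\chi_{r_i}(y)$ are independent uniform signs, so Khinchin's inequality gives $\EE|\psi(y)|^p\le(p/v)^{p/2}$. Thus $\EE\sum_{y\ne0}|\psi(y)|^p\le1/8$, and some choice of the $r_i$ is as required.
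\end{proof}

\begin{proof}[Proof of Theorem \ref{IT2}]
In this proof the constants $c_1,c_2,\dots$ and $C$ are absolute.

{\it Step 1. The dictionary.} Take $k$ and $\psi$ from Lemma \ref{Lpsi}, and let $\Lambda$ be the set of those $r$ for which $\chi_r$ occurs in $\psi$. Let $d:=\lfloor\log_2(N/v)\rfloor$. The space $\Og$ consists of the group $\FF_2^d\times\FF_2^k\times\FF_2^N$, over which the mass $1/K$ is spread uniformly, and, if $K>1$, of one more point of mass $1-1/K$. All our functions vanish at this extra point. The dictionary consists of the $2^d|\Lambda|\le N$ characters
$$
(x,y,z)\mapsto\chi_{r'}(x)\chi_r(y),\qquad r'\in\FF_2^d,\quad r\in\Lambda,
$$
and of as many other characters of the group as are needed to reach $N$. Then \eqref{UB} holds, and \eqref{Riesz} holds with equality for all $\ba$.

There are $M:=2^{k(d+1)}$ affine maps $\tau:\FF_2^d\to\FF_2^k$. For each of them put
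$$
f_\tau(x,y,z):=\psi(y+\tau(x)),\qquad u_\tau:=|f_\tau|^p,\qquad E_\tau:=\{(x,y,z):y=\tau(x)\}.
$$
If $\tau(x)=Ax+b$, then $\chi_r(y+\tau(x))=\chi_r(b)\chi_{A^{T}r}(x)\chi_r(y)$. Hence $f_\tau\in\Sigma_v(\D_N)$.

Let $\alpha:=\mu(E_\tau)=2^{-k}/K\le1/2$. By Lemma \ref{Lpsi},
\begin{equation}\label{ut}
\one_{E_\tau}\le u_\tau\le1,\qquad\|u_\tau-\one_{E_\tau}\|_1\le\frac\alpha8,\qquad\|u_\tau-\one_{E_\tau}\|_2\le\frac{\sqrt\alpha}8 .
\end{equation}
The mean $\beta:=\int u_\tau\,d\mu$ does not depend on $\tau$, and $\alpha\le\beta\le2\alpha$. Two distinct affine maps agree on at most half of $\FF_2^d$. So $\|\one_{E_\tau}-\one_{E_{\tau'}}\|_2^2\ge\alpha$, and \eqref{ut} gives
\begin{equation}\label{sep}
\|u_\tau-u_{\tau'}\|_2^2\ge\alpha/2,\qquad\tau\ne\tau' .
\end{equation}
Since $k\ge1$, $2^k\ge c(p)v^{p^*}$ and $d+1\ge\frac12\log(eN/v)$, we have
$$
\alpha^{-1}\log M\ge c'(p)Kv^{p^*}\log(2v)\log(eN/v).
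$$
Put $\rho:=m\alpha$. It remains to find absolute constants $\va_0\in(0,1/2)$ and $c_1,\theta>0$ such that \eqref{UD} fails with probability at least $\theta$ when
\begin{equation}\label{range}
0<\va\le\va_0,\qquad\rho\le c_1\va^{-2}\log M .
\end{equation}

{\it Step 2. The case $\rho\le1$.} Fix $\tau$. With probability $(1-\alpha)^m\ge4^{-\rho}\ge1/4$ no sample point lies in $E_\tau$. Conditionally on this event, by \eqref{ut}, the sum $\sum_lu_\tau(\xi^l)$ has expectation at most $\rho/(8(1-\alpha))\le\rho/4$. By Markov's inequality, with unconditional probability at least $1/8$ this sum is at most $\rho/2<(1-\va)m\beta$. In that case \eqref{UD} fails.

{\it Step 3. The case $\rho>1$.} Let
$$
Z_m:=\max_\tau\Bigl|\sum_{l=1}^m\bigl(u_\tau(\xi^l)-\beta\bigr)\Bigr| .
$$
We claim that
\begin{equation}\label{EZ}
\EE Z_m\ge c_2\min\bigl\{\rho,\sqrt{\rho\log M}\bigr\}.
\end{equation}
First let $m\ge m_0:=\lceil32\alpha^{-1}\log M\rceil$. By \eqref{sep} and Lemma \ref{LCh}, with probability at least $1-\binom M2e^{-\rho/16}\ge1/2$, the vectors $(u_\tau(\xi^l))_{l=1}^m$ are at mutual Euclidean distance at least $\sqrt\rho/2$. The symmetrization inequality and Lemma \ref{LS} give
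$$
2\EE Z_m\ge\EE\max_\tau\sum_l\epsilon_l\bigl(u_\tau(\xi^l)-\beta\bigr)=\EE\max_\tau\sum_l\epsilon_lu_\tau(\xi^l)\ge c_3\sqrt{\rho\log M}.
$$
Now let $m<m_0$. An average over $m_0$ points is the mean of the averages over all its $m$-point subsamples. Hence $\EE Z_m/m\ge\EE Z_{m_0}/m_0$. Since $m_0\alpha\le33\log M$, the previous estimate shows that the last quantity is at least $c_4\alpha$. This proves \eqref{EZ}.

As $\rho>1$ and $M\ge2$, \eqref{EZ} implies $1+\sqrt\rho\le C\EE Z_m$. Lemma \ref{LB} with $\Delta=1$ and $\sigma^2=2\alpha$ then gives
$$
\EE Z_m^2\le C\bigl(\EE Z_m+\sqrt\rho+1\bigr)^2\le C(\EE Z_m)^2 .
$$
By the Paley--Zygmund inequality, $Z_m\ge\frac12\EE Z_m$ with probability at least an absolute constant $\theta\in(0,1/8]$. On the other hand, \eqref{UD} implies $Z_m\le\va m\beta\le2\va\rho$. Under \eqref{range},
$$
2\va\rho\le2\min\bigl\{\va_0\rho,\sqrt{c_1\rho\log M}\bigr\}.
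$$
By \eqref{EZ}, this is less than $\frac12\EE Z_m$ once $\va_0$ and $\sqrt{c_1}$ are smaller than $c_2/4$. Hence \eqref{UD} fails with probability at least $\theta$.
\end{proof}

\section{Sparse sampling recovery}\label{ssr}

Dai and Temlyakov showed in \cite{DT,DTL} that universal discretization implies Lebesgue-type inequalities for sampling algorithms. Theorem \ref{IT1} lowers the number of random samples that these algorithms need. For a normed function space $X$ let
$$
\sigma_v(f,\D_N)_X:=\inf_{g\in\Sigma_v(\D_N)}\|f-g\|_X .
$$

We first consider the Weak Orthogonal Matching Pursuit (WOMP) with a weakness parameter $t\in(0,1]$, run in $L_2(\mu_m)$ as in \cite{DT}. Suppose that $\D_N$ satisfies \eqref{UB} and
\begin{equation}\label{R2}
R_1|\ba|_2\le\|f_\ba\|_2\le R_2|\ba|_2,\qquad\ba\in\CC^N,
\end{equation}
with $0<R_1\le R_2$. By \cite[Theorem 1.2]{DT}, there is an integer $c_*=c_*(t,R_1,R_2)$ with the following property. If $(1+c_*)v\le N$ and \eqref{UD} holds on $\Sigma_{(1+c_*)v}(\D_N)$ with $p=2$ and $\va=1/2$, then for every bounded measurable $f$ the approximant $g$ produced by $c_*v$ iterations of the WOMP satisfies
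\begin{equation}\label{womp}
\|f-g\|_2\le C\sigma_v(f,\D_N)_{L_\infty}
\end{equation}
with an absolute constant $C$. Theorem \ref{IT1} with $K=R_1^{-2}$ now gives the following.

\begin{Corollary}
Assume \eqref{UB} and \eqref{R2}, and let $(1+c_*)v\le N$. There are $C',c'>0$, depending only on $t$, $R_1$ and $R_2$, such that for $m\ge C'v\log(2v)\log(eN/v)$, with probability at least $1-e^{-c'm/v}$, inequality \eqref{womp} holds for all bounded measurable $f$.
\end{Corollary}

The second consequence holds for all $1\le p<\infty$. The deterministic part of its proof is the argument of \cite{DTL}. Let $\mu_\xi:=\frac12(\mu+\mu_m)$.

\begin{Corollary}
Let $1\le p<\infty$ and $2v\le N$. Assume \eqref{UB}, and assume \eqref{Riesz} for all $4v$-sparse $\ba$. Let $m\ge C(p)(Kv)^{p^*}\log(2Kv)\log(eN/v)$. Then, with probability at least $1-\exp(-c(p)m(Kv)^{-p^*})$, for every bounded measurable $f$ and every minimizer $g$ of $\|f-g\|_{L_p(\mu_m)}$ over $\Sigma_v(\D_N)$,
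$$
\|f-g\|_p\le10\,\sigma_v(f,\D_N)_{L_p(\mu_\xi)} .
$$
\end{Corollary}

\begin{proof}
By Theorem \ref{IT1}, with the stated probability \eqref{UD} holds on $\Sigma_{2v}(\D_N)$ with $\va=1/2$. For $h\in\Sigma_v(\D_N)$ we then have
$$
\|h-g\|_p\le2\|h-g\|_{L_p(\mu_m)}\le4\|f-h\|_{L_p(\mu_m)} .
$$
Hence $\|f-g\|_p\le\|f-h\|_p+4\|f-h\|_{L_p(\mu_m)}\le10\|f-h\|_{L_p(\mu_\xi)}$. It remains to take the infimum over $h$.
\end{proof}

\end{document}
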